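\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bB}{\mathbb{B}}
\newcommand{\cH}{\mathcal{H}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\begin{document}

\title{The optimal H\"older exponent for complex Hessian equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the H\"older regularity of solutions to the Dirichlet problem for the complex
$m$-Hessian equation, $2\leq m\leq n$, with density in $L^p$, $\frac nm<p<\infty$, in a strongly
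$m$-pseudoconvex domain in $\bC^n$. The optimal exponent is
$\min\{2-\frac{2n}{mp},\frac2m(1-\frac1p)\}$, with no condition on the density near the boundary.
The estimate holds at this exponent itself if and only if $p\neq\frac{n-1}{m-1}$.
\end{abstract}

\maketitle

\section*{Introduction}

Let $\Omega\subset\bC^n$ be a smoothly bounded, strongly $m$-pseudoconvex domain, $2\leq m\leq n$.
Given $\phi\in C(\partial\Omega)$ and $0\leq f\in L^p(\Omega)$, $p>n/m$, we study the Dirichlet problem
\begin{equation}
\label{heq}
\begin{cases}
	u\in SH_m(\Omega)\cap C(\bar\Omega),\\
	(dd^cu)^m\wedge\beta^{n-m}=f\beta^n & \text{in }\Omega,\\
	u=\phi & \text{on }\partial\Omega.
\end{cases}
\end{equation}
Here $SH_m(\Omega)$ denotes the $m$-subharmonic functions, $d^c=i(\bar\partial-\partial)$ and
$\beta=dd^c|z|^2$. Throughout, $q$ is the conjugate exponent of $p$. The problem has a unique solution,
by Ko\l odziej \cite{K} for the Monge-Amp\`ere equation ($m=n$) and by Dinew and Ko\l odziej \cite{DK}
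for $m<n$.

For $m=n$ and $\phi\in C^{1,1}(\partial\Omega)$, Guedj, Ko\l odziej and Zeriahi \cite{GKZ} proved that $u$ is
H\"older continuous with any exponent below $\frac{2}{nq+1}$ if $f$ is bounded near $\partial\Omega$.
See \cite{HZ1} and its references for general densities and H\"older boundary data. An example of
Pli\'s \cite{P}, adapted in \cite{GKZ}, excludes exponents above $\frac{2}{nq}$. On compact K\"ahler
manifolds Hu and Zhou \cite{HZ2} have recently reached every exponent below $\frac2{nq}$ by means of the
twisted K\"ahler-Ricci flow. They report that McCleerey announced the same estimate, and they leave the
exponent $\frac{2}{nq}$ open.

For $1<m<n$ the known exponents are expressed through
$$
	\gamma_r=\frac{r(mp-n)}{r(mp-n)+mnp}.
$$
Let $\phi\in C^{1,1}(\partial\Omega)$. Nguyen \cite{N1} obtained all exponents below $2\gamma_1$ when $f$
is bounded near $\partial\Omega$, and all exponents below $\gamma_2$ under a growth condition on $f$
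there. For arbitrary $f\in L^p(\Omega)$, Charabati \cite{Ch} obtained the exponents below $\gamma_1$, and
those below $\min\{\frac12,2\gamma_1\}$ if $p\geq 2n/m$. Right hand sides admitting a H\"older
continuous subsolution are treated in \cite{BZ}, \cite{KN}.

The aim of this paper is to find the exact range of H\"older exponents for \eqref{heq}. Put
\begin{equation}
\label{alphap}
	p_*=\frac{n-1}{m-1},\qquad
	\alpha_p=\min\Big\{2-\frac{2n}{mp},\ \frac{2}{mq}\Big\}=
	\begin{cases}
		2-\frac{2n}{mp} & \text{if } p\leq p_*,\\[2pt]
		\frac{2}{mq} & \text{if } p\geq p_*.
	\end{cases}
\end{equation}
We write $C^{2\alpha}$ for $C^{0,2\alpha}$ if $2\alpha\leq1$, and for $C^{1,2\alpha-1}$ if $1<2\alpha<2$.
All these spaces contain $C^{1,1}$. Our main result is the following.

\begin{theorem}
\label{main}
Let $\Omega$ be a smoothly bounded, strongly $m$-pseudoconvex domain, $2\leq m\leq n$, and let
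$\frac nm<p\leq\infty$. Let $0<\alpha<1$ satisfy
\begin{equation}
\label{range}
	\alpha\leq\alpha_p\ \text{ if }p\neq p_*,\qquad \alpha<\alpha_p\ \text{ if }p=p_*.
\end{equation}
If $0\leq f\in L^p(\Omega)$ and $\phi\in C^{2\alpha}(\partial\Omega)$, then the solution of \eqref{heq}
belongs to $Lip_\alpha(\bar\Omega)$, and
$$
	\|u\|_\alpha\leq C(\Omega,m,p,\alpha)\,
	\big(\|\phi\|_{C^{2\alpha}(\partial\Omega)}+\|f\|_{L^p(\Omega)}^{1/m}\big).
$$
\end{theorem}

The range \eqref{range} cannot be enlarged in any domain, even for zero boundary data.

\begin{theorem}
\label{sharp}
Let $\Omega$, $m$, $p$ be as in Theorem~\ref{main}. Let $\omega$ be a positive function on $(0,\infty)$
such that either
\begin{enumerate}
\item[(a)] $\omega(t)=o(t^{\alpha_p})$ as $t\to0$, or
\item[(b)] $p=p_*$ and $\omega(t)=t^{\alpha_p}$.
\end{enumerate}
Then there are $0\leq f\in L^p(\Omega)$, smooth near $\partial\Omega$, and a closed ball $K\subset\Omega$
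such that the solution of \eqref{heq} with $\phi=0$ satisfies
$$
	\sup_{x,y\in K,\ x\neq y}\frac{|u(x)-u(y)|}{\omega(|x-y|)}=+\infty .
$$
\end{theorem}

One always has $\alpha_p>\frac nm\cdot2\gamma_1$. For bounded densities, for instance, $\frac2{n+1}$ is
replaced by $\frac2m$. If $m=n$, then $p>p_*=1$, so solutions of the Monge-Amp\`ere equation lie in
$Lip_{2/(nq)}(\bar\Omega)$ for all $1<p<\infty$. The two theorems decide every exponent $0<\alpha<1$.
We have $\alpha_p<1$ except when $m=2$ and $p=\infty$. In that case we get all exponents below
$\alpha_p=1$, and we do not know whether $u$ must be Lipschitz.

Since the exponent $\alpha_p$ is attained for $p<p_*$, we also obtain the volume-capacity inequality of
Dinew and Ko\l odziej at its critical exponent $\frac n{n-m}$ (Corollary~\ref{volcap}).

As in \cite{GKZ} and \cite{N1}, we compare $u$ with a regularization $u_\delta$. Those papers use the
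smallness of $u_\delta-u$ in $L^1$ or $L^2$. We choose the kernel so that
$\Delta u_\delta\geq\delta^{-2}(u_\delta-u)$. Then the complex Hessian of $u_\delta$ has a large eigenvalue
wherever $u_\delta-u$ is large, and a test function is needed only in the other $n-1$ directions. This is
the source of the threshold $\frac{n-1}{m-1}$.

Section~\ref{msub} collects the facts on $m$-subharmonic functions that we use.
In Section~\ref{stability} we prove a stability estimate, Theorem~\ref{se}, for comparison functions with
large Laplacian. In Section~\ref{holder} it is applied twice, in the interior and at the boundary, to prove
Theorem~\ref{main}. Theorem~\ref{sharp} is proved in Section~\ref{examples}.

\section{$m$-subharmonic functions}
\label{msub}

Volumes and $L^p$ norms refer to $dV=\beta^n$. We write $B(a,r)$ for open balls, $\bB$ for the unit ball,
and $\Delta$ for the Euclidean Laplacian. For a function $v$ on a set $E$ we put
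$$
	[v]_{\alpha,E}=\sup_{x,y\in E,\ x\neq y}\frac{|v(x)-v(y)|}{|x-y|^\alpha}.
$$
The space $Lip_\alpha(\bar\Omega)$ has the norm $\|v\|_\alpha=\sup|v|+[v]_{\alpha,\bar\Omega}$. The
letters $c,C$ denote positive constants which may change from line to line.

\subsection{$m$-subharmonic functions}
Let $\sigma_k$ be the $k$-th elementary symmetric polynomial and
$$
	\bar\Gamma_m=\{\lambda\in\bR^n:\sigma_1(\lambda)\geq0,\dots,\sigma_m(\lambda)\geq0\}.
$$
This is a convex cone, and deleting a coordinate of a vector in $\bar\Gamma_m$ gives a vector in
$\bar\Gamma_{m-1}\subset\bR^{n-1}$ (see \cite{Ga}, \cite{W}). We say that a Hermitian form is in
$\bar\Gamma_m$ if its vector of eigenvalues is. The complex Hessian of $v$, viewed as a Hermitian form, is
denoted by $\cH v$. Thus $\Delta v=4\tr\cH v$.

\begin{definition}
A $C^2$ function $v$ is $m$-subharmonic ($m$-sh) if $\cH v\in\bar\Gamma_m$ at every point. A general
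subharmonic function $u$ is $m$-sh if
$dd^cu\wedge dd^cv_1\wedge\dots\wedge dd^cv_{m-1}\wedge\beta^{n-m}\geq0$
for all $m$-sh functions $v_1,\dots,v_{m-1}$ of class $C^2$.
\end{definition}

We use the following facts from \cite{Bl}. The class $SH_m$ contains the plurisubharmonic functions. It is
stable under sums, maxima, convolution with nonnegative kernels and composition with convex increasing
functions. For continuous $m$-sh functions $u_1,\dots,u_m$ the product
$dd^cu_1\wedge\dots\wedge dd^cu_m\wedge\beta^{n-m}$ is a nonnegative measure. It is symmetric,
multilinear, and weakly continuous under uniform convergence. In particular, writing
$H_m(u)=(dd^cu)^m\wedge\beta^{n-m}$, we have
\begin{equation}
\label{mixed}
	H_m(v+w)\geq dd^cv\wedge(dd^cw)^{m-1}\wedge\beta^{n-m}
\end{equation}
for continuous $m$-sh $v,w$. If $m<n$ and $\kappa=\frac{2(n-m)}m$, then $-|z|^{-\kappa}$ is $m$-sh in
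$\bC^n$, and its Hessian measure vanishes outside the origin.

For a Hermitian form $A$ on $\bC^n$ and a unit vector $e$ we set
$$
	\mu(A,e)=\min\{\tr(A|_W): W\text{ a complex subspace},\ e\in W,\ \dim W=n-m+1\}.
$$
This function is Lipschitz in $A$ and invariant under the unitary group acting on the pair $(A,e)$.
Hence it is jointly continuous.

\begin{lemma}
\label{alg}
{\rm (a)} If $A\in\bar\Gamma_m$ and $e$ is a unit eigenvector for the largest eigenvalue of $A$, then
$\mu(A,e)\geq\frac1{3n}\tr A$.

{\rm (b)} Write $z=(z_1,z')\in\bC\times\bC^{n-1}$ and $e_1=(1,0)$. Let $v$ be $C^2$ with
$\mu(\cH v,e_1)\geq1$, and let $w=w(z')$ be $C^2$ and plurisubharmonic. Then
$$
	dd^cv\wedge(dd^cw)^{m-1}\wedge\beta^{n-m}\geq c(n,m)\,(\det\cH_{z'}w)^{\frac{m-1}{n-1}}\beta^n .
$$
\end{lemma}

\begin{proof}
(a) Let $a_1\geq\dots\geq a_n$ be the eigenvalues and $T=\sum_{j>m}a_j$. The trace of $A$ on a subspace
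of dimension $n-m$ is at least $T$, so $\mu(A,e)\geq a_1+T$. The vector $(a_{m-1},\dots,a_n)$ lies in
$\bar\Gamma_2$, so its length is at most the sum of its entries. Therefore
$$
	\tfrac1{\sqrt2}(a_{m-1}+a_m)\leq a_{m-1}+a_m+T .
$$
This gives $-T\leq(2-\sqrt2)a_1$, and $a_1+T\geq(\sqrt2-1)a_1\geq\frac1{3n}\tr A$.

(b) At a given point diagonalize $\cH_{z'}w$ by a unitary change of $z'$. Let $b_2,\dots,b_n\geq0$ be its
eigenvalues. Up to a positive constant, the density of the left hand side is
$$
	\sum_{I\subset\{2,\dots,n\},\ |I|=m-1}\ \prod_{i\in I}b_i\ \sum_{j\notin I}v_{j\bar j}.
$$
Each inner sum contains the index $j=1$ and has $n-m+1$ terms, so it is at least $1$. The
arithmetic-geometric mean inequality finishes the proof.
\end{proof}

\subsection{$m$-pseudoconvex domains}
A smoothly bounded domain $\Omega$ is strongly $m$-pseudoconvex if it has a defining function $\rho$,
smooth near $\bar\Omega$, such that for some $\sigma>0$
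\begin{equation}
\label{rho}
	(dd^c\rho)^k\wedge\beta^{n-k}\geq\sigma\beta^n\ \text{ on }\bar\Omega,\qquad1\leq k\leq m.
\end{equation}
Thus $\rho<0$ in $\Omega$, while $\rho=0$ and $d\rho\neq0$ on $\partial\Omega$. We fix such a $\rho$ with
$|\nabla\rho|\leq1$ on $\bar\Omega$, so that $|\rho|\leq\dist(\cdot,\partial\Omega)$ in $\Omega$.

In such a domain \eqref{heq} is solvable for all $\phi\in C(\partial\Omega)$ and $0\leq f\in L^p(\Omega)$,
$p>n/m$ (\cite{DK}, Theorem 2.10, and \cite{K}). Our test functions will come from the next result.
The existence part is due to Caffarelli, Kohn, Nirenberg and Spruck \cite{CKNS}, and the bound to
Ko\l odziej \cite{K}. For $k=1$ it is classical.

\begin{theorem}
\label{ma}
Let $k\geq1$, $s>1$, and let $g>0$ be smooth on the closed unit ball of $\bC^k$, with
$\|g\|_{L^s}\leq2$. Then there is a smooth plurisubharmonic function $w$ in this ball such that
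$\det\cH w=g$ and $-C(k,s)\leq w\leq0$.
\end{theorem}

\subsection{Comparison principle}

\begin{lemma}[\cite{N2}, Theorem 1.14 and Corollary 1.15]
\label{cp}
Let $D\subset\bC^n$ be bounded and open, and let $u,v\in SH_m(D)\cap C(\bar D)$ satisfy $v\leq u$ on
$\partial D$. Then
$$
	\int_{\{u<v\}}H_m(v)\leq\int_{\{u<v\}}H_m(u).
$$
If moreover $H_m(u)\leq H_m(v)$, then $v\leq u$ in $D$.
\end{lemma}

\section{Stability estimates}
\label{stability}

The goal of this section is Theorem~\ref{se}. We first prove a substitute for the volume-capacity
inequality, in which one factor of the Hessian measure is prescribed. Set
$$
	\theta_*=\frac{n-m}{n-1}=1-\frac1{p_*}\in[0,1).
$$
In the next two lemmas $E$ is a union of $N\geq1$ disjoint open balls of radius $1$, and $X$ is the set of
their centers. Further, $v\in C^2(E)$ is $m$-sh and satisfies $\mu(\cH v,e)\geq1$ on $E$ for one fixed
unit vector $e$. For a continuous $m$-sh function $w$ we write
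$$
	I(w,E)=\int_Edd^cv\wedge(dd^cw)^{m-1}\wedge\beta^{n-m}.
$$
The idea of testing Hessian capacities with solutions of Monge-Amp\`ere equations comes from
\cite{DK}, Proposition 2.1. Here the equation is solved on the hyperplane $e^\perp$.

\begin{lemma}
\label{loc}
Let $\theta_*<\theta<1$ and $E\subset B(a,R)$. There is a smooth plurisubharmonic function $w$ in
$B(a,3R)$ such that $-1\leq w\leq0$ and
$$
	I(w,E)\geq c(n,m,\theta)\,R^{-2(n-1)(\theta-\theta_*)}N^\theta .
$$
\end{lemma}

\begin{proof}
We may assume $a=0$ and $e=e_1$. For $y$ in the unit ball of $\bC^{n-1}$ let $\nu(y)$ be the number of
points $x=(x_1,x')\in X$ with $|3Ry-x'|<\frac12$. The slice $\{z_1:(z_1,3Ry)\in E\}$ contains $\nu(y)$
disjoint discs of radius $\frac12$. Since $\nu$ takes integer values,
$$
	J:=\int\nu^{1/\theta}\,dV\geq\int\nu\,dV=cNR^{-2(n-1)}.
$$
Put $s=\frac{1-\theta_*}{1-\theta}>1$ and $g_0=(\nu^{1/\theta}/J)^{1/s}$. Then
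$$
	\|g_0\|_{L^s}=1,\qquad\int\nu\,g_0^{1-\theta_*}\,dV=J^\theta .
$$
The function $g_0$ is bounded, and it is locally constant off finitely many spheres. So it has a smooth
positive majorant $g$ with $\|g\|_{L^s}\leq2$. Let $\tilde w$ be given by Theorem~\ref{ma} with $k=n-1$,
and put $w(z)=\tilde w(z'/3R)/C(n-1,s)$. As $\frac{m-1}{n-1}=1-\theta_*$, Lemma~\ref{alg}(b) and Fubini's
theorem yield
$$
	I(w,E)\geq cR^{-2(m-1)}R^{2(n-1)}\int\nu\,g_0^{1-\theta_*}\,dV
	\geq cR^{2(n-m)}\big(NR^{-2(n-1)}\big)^\theta .
$$
This is the assertion.
\end{proof}

For exponents below $\theta_*$ the dependence on $R$ disappears.

\begin{lemma}
\label{glob}
Let $m<n$ and $0<\theta<\theta_*$. There is a continuous $m$-sh function $w$ in $\bC^n$ such that
$-1\leq w\leq0$ and $I(w,E)\geq c(n,m,\theta)N^\theta$.
\end{lemma}

\begin{proof}
We first extract well separated clusters from $X$. Let $\kappa=\frac{2(n-m)}m$ and
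$\Lambda=4N^{1/\kappa}$, and fix an integer $l\geq 1$ with $(1-\frac1l)\theta_*>\theta$. For $x\in X$ put
$N_j(x)=\#(X\cap B(x,\Lambda^j))$. Since $1\leq N_0(x)\leq\dots\leq N_l(x)\leq N$, there is
$0\leq j<l$ with
$$
	N_{j+1}(x)\leq N^{1/l}N_j(x).
$$
One value of $j$ serves for all points of a set $X'\subset X$ with $\#X'\geq N/l$. Choose a maximal
subset $\{x_i\}$ of $X'$ with mutual distances at least $\Lambda^{j+1}$. The balls
$B(x_i,\Lambda^{j+1})$ cover $X'$. Hence the disjoint sets $X_i=X\cap B(x_i,\Lambda^j)$ satisfy
\begin{equation}
\label{cluster}
	\sum_i\#X_i\geq N^{-1/l}\sum_iN_{j+1}(x_i)\geq l^{-1}N^{1-1/l}.
\end{equation}

Let $E_i$ be the union of the unit balls centered in $X_i$, and let $R=2\Lambda^j$. Then
$E_i\subset B(x_i,R)$. Apply Lemma~\ref{loc} to $E_i$, with an exponent $\theta'\in(\theta_*,1)$ to be
chosen, and call the resulting function $\tilde w_i$. Set
$$
	b=(1-2^{-\kappa})^{-1},\qquad G_i(z)=-b\,(|z-x_i|/R)^{-\kappa},
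$$
$$
	w_i=\begin{cases}
		\max\{\tilde w_i+1-b,\ G_i\} & \text{in }B(x_i,3R),\\
		G_i & \text{elsewhere}.
	\end{cases}
$$
For $|z-x_i|\geq2R$ we have $G_i\geq1-b$, so $w_i=G_i$ there. Thus $w_i$ is continuous and $m$-sh in
$\bC^n$, and $\max\{-b,G_i\}\leq w_i\leq0$. In $B(x_i,R)$ we have $G_i\leq-b$, so
$w_i=\tilde w_i+1-b$ there.

Any point of $\bC^n$ has distance at least $\Lambda^{j+1}/2=RN^{1/\kappa}$ from all the $x_i$, with at
most one exception. It follows that $\sum_iw_i\geq-b-N\cdot b/N=-2b$. Put $w=\frac1{2b}\sum_iw_i$.
By the positivity of mixed Hessian measures and by \eqref{cluster},
\begin{align*}
	I(w,E)\geq c\sum_iI(\tilde w_i,E_i)
	&\geq cR^{-2(n-1)(\theta'-\theta_*)}\Big(\sum_i\#X_i\Big)^{\theta'}\\
	&\geq cN^{-2(n-1)(\theta'-\theta_*)l/\kappa+(1-1/l)\theta'}.
\end{align*}
The last exponent exceeds $\theta$ when $\theta'$ is close enough to $\theta_*$.
\end{proof}

We shall also use an iteration of De Giorgi type (cf. \cite{EGZ}, Lemma 2.4). It is needed for exponents on
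both sides of $1$.

\begin{lemma}
\label{iter}
Let $g:[0,1)\to(0,\infty)$ be nonincreasing. Suppose that $A,k,\gamma>0$, $\gamma\neq1$, and
$$
	g(t+\tau)\leq A\tau^{-k}g(t)^\gamma\qquad\text{for }0\leq t<t+\tau<1.
$$
Then $g(\frac12)^{1-\gamma}\leq C(k,\gamma)A$.
\end{lemma}

\begin{proof}
If $\gamma<1$, put $y_j=\log g(2^{-j-1})$ for $j\geq0$. Then
$$
	y_j\leq\log A+k(j+2)\log2+\gamma y_{j+1}.
$$
The sequence $(y_j)$ is bounded, so iteration gives $(1-\gamma)y_0\leq\log A+C$.
If $\gamma>1$, put $y_j=-\log g(\frac34-2^{-j-2})$. Then
$$
	y_j\leq\gamma^{-1}\big(\log A+k(j+3)\log2+y_{j+1}\big).
$$
This sequence is bounded too, and we get $(\gamma-1)y_0\leq\log A+C$.
\end{proof}

We can now prove the estimate on which Theorem~\ref{main} rests.

\begin{theorem}[Stability estimate]
\label{se}
Let $\frac nm<p\leq\infty$, $p\neq p_*$, and let $0<\alpha<1$, $L\geq1$, $h>0$, $\delta>0$. Let
$D\subset\Omega$ be open and let $u,v\in SH_m(D)\cap C(\bar D)$, with $H_m(u)=f\beta^n$, $f\in L^p(D)$.
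Assume that
\begin{enumerate}
\item[(i)] $v\leq u$ on $\partial D$ and $\sup_D(v-u)\geq h$;
\item[(ii)] $\Delta v\geq L^{-1}h\delta^{-2}$ in $\{v>u\}$, in the sense of distributions.
\end{enumerate}
If $p<\infty$, assume also that $v\in C^2(D)$ and
\begin{enumerate}
\item[(iii)] $\delta^\alpha[v-u]_{\alpha,\bar D}+\delta^2\sup_D|\nabla^2v|
	+\delta^{2+\alpha}[\nabla^2v]_{\alpha,D}\leq Lh$.
\end{enumerate}
Then
$$
	h\leq C\|f\|_{L^p(D)}^{1/m}\,\delta^{\alpha_p},\qquad C=C(n,m,p,\alpha,L,\diam\Omega).
$$
\end{theorem}

\begin{proof}
Fix $a\in\Omega$ and replace $u,v$ by $h^{-1}u(a+\delta z)$ and $h^{-1}v(a+\delta z)$. The hypotheses
now hold with $h=\delta=1$, the new set $D$ lies in $B(0,R)$, and the new density has $L^p$ norm $F$, where
$$
	R=\delta^{-1}\diam\Omega,\qquad F=h^{-m}\delta^{2m-2n/p}\|f\|_{L^p}.
$$
Note that $2(n-1)(\frac1q-\theta_*)=(2m-\frac{2n}p)-\frac2q$. So, with $x_+=\max\{x,0\}$, we have to prove
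\begin{equation}
\label{goal}
	F\,R^{2(n-1)(\frac1q-\theta_*)_+}\geq c .
\end{equation}
For $0\leq t<1$ let $U_t=\{z\in D:v-u>t\}$. This open set is nonempty by (i). Let $g(t)>0$ be its volume.

Suppose first that $p=\infty$, and put $v'=v+\frac12(R^{-2}|z|^2-1)$. The open set $\{v'>u\}$ is nonempty
and contained in $U_0$. On this set $H_m(v')\geq cR^{-2(m-1)}\beta^n$, by \eqref{mixed} and (ii).
Lemma~\ref{cp} gives $F\geq cR^{-2(m-1)}$, which is \eqref{goal}.

From now on $p<\infty$. We claim that for $\theta\in(0,1)$, $\theta\neq\theta_*$, and
$0\leq t<t+\tau<1$,
\begin{equation}
\label{step}
	g(t+\tau)^\theta\leq C_\theta\,\tau^{-m-4n/\alpha}\,F\,R^{2(n-1)(\theta-\theta_*)_+}\,g(t)^{1/q}.
\end{equation}
Let $r=c_0\tau^{1/\alpha}$, where $0<c_0<1$ and $Lc_0^\alpha\leq\frac12$. By (iii), and because
$v\leq u$ on $\partial D$,
\begin{equation}
\label{ball}
	B(x,r)\subset U_{t+\tau/2}\qquad\text{for every }x\in U_{t+\tau}.
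\end{equation}
For such $x$, (ii) and Lemma~\ref{alg}(a) give a unit vector $e$ with
$\mu(\cH v(x),e)\geq\frac1{12nL}$. Now use (iii) and the uniform continuity of $\mu$ on compact sets.
If $c_0=c_0(n,m,\alpha,L)$ is small enough, we may choose $e$ from a finite set depending only on
$n,m,L$ in such a way that
$$
	\mu(\cH v,e)\geq\tfrac1{24nL}\quad\text{on }B(x,r).
$$
A maximal subset of $U_{t+\tau}$ with mutual distances at least $2r$ has at least
$cr^{-2n}g(t+\tau)\geq cg(t+\tau)$ points. Keep those which share the most frequent vector $e$. We obtain
$N\geq cg(t+\tau)$ disjoint balls of radius $r$, whose union $E$ lies in $U_{t+\tau/2}$.

Apply Lemma~\ref{loc} if $\theta>\theta_*$, and Lemma~\ref{glob} if $\theta<\theta_*$, to the set
$r^{-1}E\subset B(0,R/r)$ and the function $24nL\,r^{-2}v(rz)$. Scaling back, we find a continuous $m$-sh
function $w$ near $\bar D$ with $-1\leq w\leq0$ and
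\begin{align*}
	I(w,E)&\geq c\,r^{2(n-m+1)}(R/r)^{-2(n-1)(\theta-\theta_*)_+}N^\theta\\
	&\geq c\,r^{4n}R^{-2(n-1)(\theta-\theta_*)_+}g(t+\tau)^\theta .
\end{align*}
The function $v'=v-t+\frac\tau2w$ satisfies $v'\leq u$ on $\partial D$, and
$E\subset\{v'>u\}\subset U_t$. By \eqref{mixed}, Lemma~\ref{cp} and H\"older's inequality,
$$
	(\tau/2)^{m-1}I(w,E)\leq\int_{\{v'>u\}}H_m(v')\leq\int_{U_t}H_m(u)\leq F\,g(t)^{1/q}.
$$
This proves \eqref{step}.

If in addition $\theta\neq\frac1q$, then Lemma~\ref{iter} with $\gamma=\frac1{q\theta}$ turns \eqref{step} into
\begin{equation}
\label{half}
	g(\tfrac12)^{\theta-\frac1q}\leq C_\theta\,F\,R^{2(n-1)(\theta-\theta_*)_+}.
\end{equation}
Let $p<p_*$. Then we can take $\frac1q<\theta<\theta_*$. By \eqref{ball} with $t=\frac12$ and
$\tau=\frac14$ we have $g(\frac12)\geq c$. So \eqref{half} gives $F\geq c$, as required.

Let $p>p_*$. Then $\theta_*<\frac1q<1$, and we can take both values $\theta=\frac1q\pm\varepsilon$ for a
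small $\varepsilon=\varepsilon(n,m,p)>0$. Inequality \eqref{half} becomes
$$
	\Big(\frac{g(\frac12)}{R^{2(n-1)}}\Big)^{\pm\varepsilon}\leq C\,F\,R^{2(n-1)(\frac1q-\theta_*)}.
$$
For one of the two signs the left hand side is at least $1$, and \eqref{goal} follows.
\end{proof}

\section{H\"older continuity of the solution}
\label{holder}

Let $G$ be the multiple of $(|z|^{2-2n}-1)_+$ with integral $1$. Up to a constant, it is the Green
function of $\bB$ with pole at $0$. Put $G_\delta(z)=\delta^{-2n}G(z/\delta)$ and
$$
	\Omega_\delta=\{z\in\Omega:\dist(z,\partial\Omega)>\delta\}.
$$
For $u\in SH_m(\Omega)\cap C(\bar\Omega)$ and $z\in\bar\Omega_\delta$, let $u_\delta(z)=u*G_\delta(z)$,
and let $\hat u_\delta(z)$ be the mean of $u$ over the sphere $\partial B(z,\delta)$. Then $u_\delta$ is
continuous, it is $m$-sh in $\Omega_\delta$, and $u\leq u_\delta\leq\hat u_\delta$.

The distribution $\Delta G$ is a multiple of the difference between the normalized measure on the unit
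sphere and the Dirac mass at $0$. Testing on $|z|^2$ shows that the factor is $4n$. Hence
\begin{equation}
\label{lap}
	\Delta u_\delta=4n\,\delta^{-2}(\hat u_\delta-u)\geq4n\,\delta^{-2}(u_\delta-u)
	\quad\text{in }\Omega_\delta .
\end{equation}

The H\"older norm of $u$ can be recovered from $u_\delta$. This is a case of \cite{HZ1}, Lemma 2.1 (see also
\cite{GKZ}, Lemma 4.2). We include a short proof.

\begin{lemma}
\label{rec}
Let $0<\alpha<1$. Suppose that $|u(z)-u(\xi)|\leq A|z-\xi|^\alpha$ for $z\in\bar\Omega$,
$\xi\in\partial\Omega$, and that $u_\delta-u\leq A\delta^\alpha$ in $\Omega_{2\delta}$ for all $\delta>0$.
Then $[u]_{\alpha,\bar\Omega}\leq C(n,\alpha)A$.
\end{lemma}

\begin{proof}
Let $\omega$ be the modulus of continuity of $u$ on $\bar\Omega$. Let $|x-y|\leq r$ and $\delta=kr$, with
$k\geq1$ to be chosen. If $x$ or $y$ is outside $\Omega_{2\delta}$, comparison with a nearest boundary
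point gives $|u(x)-u(y)|\leq5A\delta^\alpha$. Otherwise, since $\nabla G\in L^1$,
$$
	|u_\delta(x)-u_\delta(y)|
	=\Big|\int\big(G_\delta(x-\zeta)-G_\delta(y-\zeta)\big)\big(u(\zeta)-u(x)\big)\,dV(\zeta)\Big|
	\leq\frac{C_n}k\,\omega(2\delta).
$$
Thus $\omega(r)\leq5A(kr)^\alpha+C_nk^{-1}\omega(2kr)$ for all $r>0$. Choose $k$ with
$C_nk^{-1}(2k)^\alpha\leq\frac12$. For each $r_0>0$ the finite number
$Q=\sup_{r\geq r_0}r^{-\alpha}\omega(r)$ then satisfies $Q\leq5Ak^\alpha+Q/2$.
\end{proof}

In the next two propositions we assume that
\begin{equation}
\label{ass}
	\tfrac nm<p\leq\infty,\quad p\neq p_*,\quad0<\alpha<1,\quad\alpha\leq\alpha_p,\quad
	0\leq f\in L^\infty(\Omega).
\end{equation}
The constants depend only on $\Omega,m,p,\alpha$. The boundedness of $f$ serves to make the
quantities that we estimate finite. First we reduce the problem to the boundary.

\begin{proposition}
\label{int}
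Assume \eqref{ass}. Let $u$ solve \eqref{heq} and satisfy $|u(z)-u(\xi)|\leq B|z-\xi|^\alpha$ for all
$z\in\bar\Omega$, $\xi\in\partial\Omega$. Then
$$
	[u]_{\alpha,\bar\Omega}\leq C\big(B+\|f\|_{L^p(\Omega)}^{1/m}\big).
$$
\end{proposition}

\begin{proof}
For those $\delta$ with $\Omega_{2\delta}\neq\emptyset$ put
$$
	T(\delta)=\delta^{-\alpha}\sup_{\Omega_{2\delta}}(u_\delta-u),\qquad T=\sup_\delta T(\delta).
$$
By Lemma~\ref{rec} it suffices to estimate $T$. On $\partial\Omega_{2\delta}$ we have
$u_\delta-u\leq5B\delta^\alpha$. So, whenever $T(\delta)>10B$, the data
\begin{equation}
\label{data}
	D=\Omega_{2\delta},\qquad h=\tfrac12T(\delta)\delta^\alpha,\qquad v=u_\delta-h
\end{equation}
satisfy condition (i) of Theorem~\ref{se}. By \eqref{lap} they satisfy (ii) with $L=1$. The case
$p=\infty$ of that theorem gives $h\leq C\|f\|_{L^\infty}^{1/m}\delta^{2/m}$. As $\alpha\leq\frac2m$, we get
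$$
	T\leq10B+C\|f\|_{L^\infty}^{1/m}<\infty .
$$
This settles the case $p=\infty$.

Let $p<\infty$. We may assume $T>20B$. Then $S:=[u]_{\alpha,\bar\Omega}\leq CT$ by Lemma~\ref{rec}.
Choose $\delta$ with $T(\delta)>T/2$ and take the data \eqref{data}. Then $S\delta^\alpha\leq Ch$.
We check (iii). Clearly $[v-u]_{\alpha,\bar D}\leq2S$. Let $x\in D$. On $B(x,\delta)$ we have, by the
equality in \eqref{lap},
$$
	|u_\delta-u(x)|\leq2S\delta^\alpha,\qquad|\Delta u_\delta|\leq4nS\delta^{\alpha-2},\qquad
	[\Delta u_\delta]_{\alpha,B(x,\delta)}\leq8nS\delta^{-2}.
$$
The interior Schauder estimate (\cite{GT}, Theorem 4.6) gives
$$
	\delta^2\sup_{B(x,\delta/2)}|\nabla^2u_\delta|
	+\delta^{2+\alpha}[\nabla^2u_\delta]_{\alpha,B(x,\delta/2)}\leq CS\delta^\alpha .
$$
For points of $D$ at distance at least $\delta/2$, the H\"older quotient of $\nabla^2u_\delta$ is
controlled by the bound on $|\nabla^2u_\delta|$. So (iii) holds with $L=L(n,\alpha)$, and Theorem~\ref{se}
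yields
$$
	T\leq4h\delta^{-\alpha}\leq C\|f\|_{L^p}^{1/m}\delta^{\alpha_p-\alpha}\leq C\|f\|_{L^p}^{1/m}.
	\qedhere
$$
\end{proof}

The same stability estimate provides the barrier. For this reason no condition on $f$ near
$\partial\Omega$ is needed.

\begin{proposition}
\label{bdry}
Assume \eqref{ass}, and let $u_0$ solve \eqref{heq} with $\phi=0$. Then
$$
	-C\|f\|_{L^p(\Omega)}^{1/m}\,|\rho|^\alpha\leq u_0\leq0\quad\text{in }\Omega .
$$
\end{proposition}

\begin{proof}
By \eqref{rho} and Lemma~\ref{cp}, $(\|f\|_{L^\infty}/\sigma)^{1/m}\rho\leq u_0\leq0$. Hence
$B=\sup_\Omega|u_0|\,|\rho|^{-\alpha}$ is finite. We may assume $B>\|f\|_{L^p}^{1/m}$. Then
Proposition~\ref{int} gives
\begin{equation}
\label{u0}
	[u_0]_{\alpha,\bar\Omega}\leq CB .
\end{equation}
On $[-2,-\frac12]$ let $\chi$ be the average of the strictly convex function $-|t|^\alpha$ and of the affine
function with the same values at the endpoints. Then $\chi',\chi''\geq c>0$, and
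$\chi(-1)=-1+2\varepsilon$ with $\varepsilon=\varepsilon(\alpha)>0$. Choose $z_0\in\Omega$ with
$|u_0(z_0)|\geq(1-\varepsilon)B|\rho(z_0)|^\alpha$, and put
$$
	\delta=|\rho(z_0)|,\quad D=\{z\in\Omega:\tfrac\delta2<|\rho|<2\delta\},\quad
	v=B\delta^\alpha\chi(\rho/\delta),\quad h=\varepsilon B\delta^\alpha .
$$
The function $v$ is $m$-sh in $D$. On $\partial D$ we have $v=-B|\rho|^\alpha\leq u_0$, and
$v(z_0)-u_0(z_0)\geq h$. This is condition (i) of Theorem~\ref{se}. In $D$,
$$
	\Delta v=B\delta^{\alpha-2}\big(\chi''|\nabla\rho|^2+\delta\chi'\Delta\rho\big)
	\geq cB\delta^{\alpha-2}\big(|\nabla\rho|^2+|\rho|\Delta\rho\big).
$$
The last bracket is continuous and positive on $\bar\Omega$, so (ii) holds with a uniform $L$.

Finally, extend $\chi$ and $\rho$ to smooth compactly supported functions on $\bR$ and $\bC^n$. Since
$\delta\leq\diam\Omega$, we have $|\nabla^jv|\leq CB\delta^{\alpha-j}$ in $\bC^n$ for $0\leq j\leq3$.
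Together with \eqref{u0} this gives (iii) with a uniform $L$. Theorem~\ref{se} now shows that
$\varepsilon B\delta^\alpha\leq C\|f\|_{L^p}^{1/m}\delta^{\alpha_p}$, whence $B\leq C\|f\|_{L^p}^{1/m}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
If $p=p_*$, then $\alpha\leq\alpha_{p'}$ for some $p'\in(\frac nm,p_*)$, and we replace $p$ by $p'$.
So let $p\neq p_*$. Assume first that $f$ is bounded.

The boundary data are handled by the barriers of \cite{BT}, Theorem 6.2, in the form used in \cite{N1}.
Let $M=C(\Omega,\alpha)\|\phi\|_{C^{2\alpha}(\partial\Omega)}$, with a large constant. For each
$\xi\in\partial\Omega$ there is a real affine function $\ell_\xi$, constant if $2\alpha\leq1$, such that
$$
	|\nabla\ell_\xi|\leq M,\qquad|\phi(z)-\ell_\xi(z)|\leq M|z-\xi|^{2\alpha}\quad\text{for }z\in\partial\Omega .
$$
Fix $A$ so large that $A\rho-|z|^2$ is $m$-sh in $\Omega$. Then
$$
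	b_\xi(z)=-\big(|z-\xi|^2-A\rho(z)\big)^\alpha
$$
is a convex increasing function of an $m$-sh function, so it is $m$-sh. It equals $-|z-\xi|^{2\alpha}$ on
$\partial\Omega$, and $|b_\xi(z)|\leq C|z-\xi|^\alpha$ on $\bar\Omega$. With $u_0$ as in
Proposition~\ref{bdry} we have
$$
	\ell_\xi+Mb_\xi+u_0\leq u\leq\ell_\xi-Mb_\xi\quad\text{in }\Omega .
$$
The first inequality follows from Lemma~\ref{cp}. The second is the maximum principle for the subharmonic
function $u-\ell_\xi+Mb_\xi$. By Proposition~\ref{bdry},
$$
	|u(z)-u(\xi)|\leq C\big(M+\|f\|_{L^p}^{1/m}\big)|z-\xi|^\alpha,
	\qquad z\in\bar\Omega,\ \xi\in\partial\Omega .
$$
This bounds $\sup|u|$, and Proposition~\ref{int} bounds $[u]_{\alpha,\bar\Omega}$ as asserted.

For general $f$, apply this to the densities $\min\{f,j\}$. The corresponding solutions satisfy the
asserted estimate uniformly in $j$. A subsequence converges uniformly, and the limit solves \eqref{heq}.
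By Lemma~\ref{cp} the limit is $u$.
\end{proof}

We close this section with an application. The $m$-capacity of a Borel subset $E$ of a bounded open set
$D$ is
$$
	cap_m(E,D)=\sup\Big\{\int_EH_m(w):w\in SH_m(D),\ -1\leq w\leq0\Big\}.
$$
Dinew and Ko\l odziej (\cite{DK}, Proposition 2.1) proved that $V(E)\leq C\,cap_m(E,D)^\tau$ for
$\tau<\frac n{n-m}$. See also \cite{AC} for a refinement.

\begin{corollary}
\label{volcap}
Let $2\leq m<n$. For every bounded open set $D\subset\bC^n$ and every Borel set $E\subset D$,
$$
	V(E)\leq C(n,m)\,[cap_m(E,D)]^{\frac n{n-m}}.
$$
\end{corollary}

\begin{proof}
Both sides scale in the same way under dilations, so we may assume $D\subset\bB$, and also $V:=V(E)>0$.
Let $u$ solve \eqref{heq} in $\bB$ with $f=\mathbf 1_E$ and $\phi=0$. Write
$\min u=u(z_0)=-M$, where $M=xV^{1/n}$. Then
$$
	cap_m(E,D)\geq M^{-m}V=x^{-m}V^{\frac{n-m}n},
$$
so it suffices to bound $x$. Fix $p\in(\frac nm,p_*)$ and $\alpha=\alpha_p=2-\frac{2n}{mp}$. By
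Theorem~\ref{main}, $[u]_{\alpha,\bar\bB}\leq CV^{1/(mp)}$. Hence $B(z_0,r)\subset\{u<-M/2\}$ for
$$
	r=c\,\big(MV^{-\frac1{mp}}\big)^{1/\alpha}=c\,x^{1/\alpha}V^{\frac1{2n}}.
$$
The function $v=\frac M4\max\{-1,-(2|z-z_0|/r)^{-\kappa}\}$, $\kappa=\frac{2(n-m)}m$, is negative and
$m$-sh. By scaling, $H_m(v)$ has mass $cM^mr^{2(n-m)}$ on the sphere $\partial B(z_0,r/2)$, which lies in
$\{u<v\}$. Lemma~\ref{cp} gives $cM^mr^{2(n-m)}\leq V$, that is, $x^{m+2(n-m)/\alpha}\leq C$.
\end{proof}

\section{Optimality of the exponent}
\label{examples}

We first construct local models, and then insert infinitely many of them into one solution. For $p>p_*$
the models concentrate along a complex hyperplane, in the spirit of the examples in \cite{P} and
\cite{GKZ}. For a $C^2$ function $W$ we denote by $S_m(W)$ the density of $H_m(W)$.

\begin{lemma}
\label{model}
Let $\frac nm<p\leq\infty$. There are plurisubharmonic functions $W_j\in C^2(\bar\bB)$ and positive
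numbers $\delta_j\to0$ such that
\begin{enumerate}
\item[(1)] $W_j\to0$ uniformly on $\bar\bB$, and in $C^2$ on $\{\frac12\leq|z|\leq1\}$;
\item[(2)] $\sup_j\|S_m(W_j)\|_{L^p(\bB)}<\infty$;
\item[(3)] $W_j(\pm\delta_je_1)-W_j(0)=A_j\delta_j^{\alpha_p}$, where $\inf_jA_j>0$, and $A_j\to\infty$
if $p=p_*$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{The case $p<p_*$.} Take $W=\delta^{\alpha_p}\log(\delta^2+|z|^2)$ with $\delta\to0$. Properties (1) and
(3) are clear. Moreover $S_m(W)\leq\delta^{2m-2n/p}(\delta^2+|z|^2)^{-m}$, which is bounded in $L^p$
because $mp>n$.

In the other two cases we use
$$
	\Psi(z)=\log\big(|z_1|^2+e^{\chi(z')}\big),\qquad\lambda=\frac{e^\chi}{|z_1|^2+e^\chi}\in(0,1],
$$
where $\chi$ is $C^2$ and plurisubharmonic. Direct computation gives
$$
	\cH\Psi=\lambda\,\cH\chi+\lambda^2e^{-\chi}\,|dz_1-z_1\partial\chi|^2 .
$$
So $\Psi$ is plurisubharmonic. The second form has rank one, and its trace is at most
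$\lambda(e^{-\chi}+|\nabla\chi|^2)$. Therefore
\begin{equation}
\label{dens}
	S_m(\Psi)\leq C\lambda^m|\cH\chi|^{m-1}\big(e^{-\chi}+|\nabla\chi|^2+|\cH\chi|\big).
\end{equation}
For $p<\infty$ and fixed $z'$ we also have
\begin{equation}
\label{slice}
	\int_\bC\lambda^{mp}\,dV(z_1)=Ce^{\chi(z')}.
\end{equation}

\emph{The case $p>p_*$.} Let $l=\log\delta^{-2}>8$. Put $\gamma(t)=(\frac18-t)^{-1}$ for
$0\leq t\leq\frac18-\frac1l$, and continue $\gamma$ to the right by its second order Taylor polynomial.
Then $\gamma$ is $C^2$, convex and increasing, and $\gamma\geq l$ for $t\geq\frac18$. On $[0,1]$ we have
$$
	\gamma\leq3l^3,\qquad\gamma',\gamma''\leq3\min\{\gamma,l\}^3 .
$$
Take $\chi=\gamma(|z'|^2)-l$ and $W=\delta^{\alpha_p}\Psi$. Here $m\alpha_p=2/q$ and
$e^\chi=\delta^2e^\gamma$. By \eqref{dens},
$$
	S_m(W)\leq C\delta^{-2/p}\lambda^m\gamma^{3m}e^{-\gamma}+C\delta^{2/q}l^{3m+3}\quad\text{in }\bB .
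$$
The second term tends to $0$ with $\delta$. The first term is bounded if $p=\infty$. If $p<\infty$, then
by \eqref{slice} the integral of its $p$-th power is at most
$$
	C\int_{|z'|<1}\gamma^{3mp}e^{-(p-1)\gamma}\,dV(z')\leq C .
$$
This proves (2). On $\bar\bB$ we have $|\Psi|\leq Cl^3$. If $\frac12\leq|z|\leq1$, then either
$|z_1|^2\geq\frac18$ or $\chi\geq0$. So $|z_1|^2+e^\chi\geq\frac18$ there, and the first and second
derivatives of $\Psi$ are $O(l^6)$. Thus (1) holds as $\delta\to0$. Property (3) holds with
$A_j=\log(1+e^{-8})$.

\emph{The case $p=p_*$.} Since $p>n/m$, we have $m<n$, and so $n\geq3$. For $0<\varepsilon<1$ and
$T\geq1$ take
$$
	\chi=\varepsilon\log s+(1-\varepsilon)\log\big(1+|z'|^2/T^2\big),\qquad s=1+|z'|^2 .
$$
Then
$$
	\max\{s^\varepsilon,T^{-2}s\}\leq e^\chi\leq s,\quad
	|\nabla\chi|^2+|\nabla^2\chi|\leq\frac Cs,\quad
	|\cH\chi|\leq\frac{C\varepsilon}s+\frac C{T^2+|z'|^2}.
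$$
In particular the bracket in \eqref{dens} is at most $Ce^{-\chi}$. Since $(m-1)p=n-1$, \eqref{slice} gives
$$
	\int_{\bC^n}S_m(\Psi)^p\,dV\leq C\int_{\bC^{n-1}}s^{-\varepsilon(p-1)}
	\Big(\frac{\varepsilon^{n-1}}{s^{n-1}}+\frac1{(T^2+|z'|^2)^{n-1}}\Big)\,dV(z').
$$
The first term contributes at most
$C\varepsilon^{n-1}\int_1^\infty s^{-1-\varepsilon(p-1)}ds\leq C\varepsilon^{n-2}$. The contribution of
the second tends to $0$ as $T\to\infty$, by dominated convergence. Fix $T=T(\varepsilon)$ so that the total
is at most $C\varepsilon^{n-2}$, and put
$$
	W(z)=\varepsilon^{-\frac{n-2}{mp}}\,\delta^{\alpha_p}\,\Psi(z/\delta).
$$
As $m\alpha_p=2m-2n/p$, we have $\|S_m(W)\|_{L^p}\leq C$ independently of $\varepsilon$ and $\delta$. Also
$$
	W(\pm\delta e_1)-W(0)=\varepsilon^{-\frac{n-2}{mp}}\delta^{\alpha_p}\log2 .
$$
Finally $0\leq\Psi\leq\log(1+|z|^2)$ and $|\nabla^k\Psi|\leq C_\varepsilon|z|^{-k}$ for $k=1,2$. So for
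fixed $\varepsilon$ the norms of $W$ in (1) tend to $0$ with $\delta$. It remains to take
$\varepsilon_j\to0$ and then $\delta_j$ small enough.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{sharp}]
Let $\widetilde\max$ be a regularized maximum, that is, a smooth convex function on $\bR^2$, nondecreasing in
each variable and equal to $\max\{x,y\}$ when $|x-y|\geq\frac1{10}$. We may assume
$|W_j|\leq\frac1{10}$ and $\delta_j<\frac12$ in Lemma~\ref{model}. The functions
$$
	U_j=\widetilde\max\{W_j,\ |z|^2-\tfrac12\}
$$
are $C^2$ and plurisubharmonic in $\bB$. They equal $W_j$ for $|z|\leq\frac12$ and $|z|^2-\frac12$ near
$\partial\bB$. By (1) and (2), $S_m(U_j)$ is bounded in $L^p(\bB)$. We extend
$P_j=U_j-|z|^2+\frac12$ by zero outside $\bB$. These functions are uniformly bounded.

Fix a closed ball $K\subset\Omega$ and let $b=1+\sup_\Omega|z|^2$. For large $A$ the smooth $m$-sh function
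$u_*=\widetilde\max\{A\rho,|z|^2-b\}$ equals $|z|^2-b$ on $K$ and $A\rho$ near $\partial\Omega$. Choose
disjoint balls $B(a_i,r_i)\subset K$, $i\geq1$, and set
$$
	u(z)=u_*(z)+\sum_{i\geq1}r_i^2P_{j(i)}\Big(\frac{z-a_i}{r_i}\Big),
$$
with indices $j(i)$ to be chosen. In $B(a_i,r_i)$ the function $u$ differs from
$r_i^2U_{j(i)}((z-a_i)/r_i)$ by an affine function. Hence the partial sums are $C^2$ and $m$-sh. They
converge uniformly because $r_i\to0$.

Let $f(z)=S_m(U_{j(i)})((z-a_i)/r_i)$ in $B(a_i,r_i)$, and $f=S_m(u_*)$ elsewhere. Then
$f\in L^p(\Omega)$, since $\sum r_i^{2n}<\infty$. The densities of the partial sums converge to $f$
pointwise and are at most $f+1$. So $u$ solves \eqref{heq} with this $f$ and with $\phi=0$.

For $j=j(i)$ and $t=r_i\delta_j$, property (3) gives
$$
	\frac{u(a_i+te_1)+u(a_i-te_1)-2u(a_i)}{\omega(t)}
	=2r_i^{2-\alpha_p}\,A_j\,\frac{t^{\alpha_p}}{\omega(t)}.
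$$
For fixed $i$ the right hand side tends to infinity with $j$, in both cases (a) and (b). Choosing $j(i)$ so
that it exceeds $i$ completes the proof.
\end{proof}

\begin{remark}
The exponent $2\alpha$ for the boundary data in Theorem~\ref{main} cannot be lowered either, by a known
example (see \cite{BT}, \cite{Ch}). For $0<a<1$ the function $u=-(1+\operatorname{Re}z_1)^a$ solves
\eqref{heq} in $\bB$ with $f=0$ and $\phi=-2^{-a}|z+e_1|^{2a}\in C^{2a}(\partial\bB)$. It belongs to
$Lip_\alpha(\bar\bB)$ only for $\alpha\leq a$.
\end{remark}

\end{document}
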